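\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,a4wide}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\Bk}{\tilde{\mathcal{B}}_k}
\newcommand{\bs}{\backslash}
\newcommand{\mm}{\mathsf{m}}
\newcommand{\uu}{\mathsf{u}}
\newcommand{\nn}{\mathsf{n}}
\newcommand{\nb}{\bar{\mathsf{n}}}
\newcommand{\ts}{\mathsf{t}}
\newcommand{\kk}{\mathsf{k}}
\newcommand{\sX}{\mathsf{X}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Ad}{\operatorname{Ad}}
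\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Sp}{\operatorname{Sp}}
\DeclareMathOperator*{\res}{res}

\begin{document}

\title{The second moment of standard $L$-functions of Siegel cusp forms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Standard $L$-functions, Siegel modular forms, moments, non-vanishing, Jacobi--Eisenstein series}
\subjclass[2020]{11F46, 11F66, 11F72}

\begin{abstract}
We evaluate, with a power saving, the second moment of the central standard $L$-values of Siegel eigenforms of degree two and a single large weight $k$, weighted by the inverse of the adjoint $L$-value. This confirms the order of magnitude expected by Blomer and Das. Consequences are the Lindel\"of hypothesis in mean square and non-vanishing for a positive weighted proportion of the forms of every large weight.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Statement of results}
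Let $\mathcal B_k$ be a Hecke eigenbasis of the Siegel cusp forms of weight $k$ for $\Sp_4(\Z)$, and let $\Bk$ be what remains after discarding the Saito--Kurokawa lifts. This family has $k^3/8640+O(k^2)$ members. Each has a standard $L$-function $D(s,F)$, an Euler product of degree five with conductor $k^4$ and root number $+1$.

Blomer and Das \cite{BD} recently computed a first moment of $D(1/2,F)$, with the weights that come from Kitaoka's formula. They inferred that $D(1/2,F)\neq0$ for at least one $F\in\Bk$, and that
\[
\sum_{F\in\Bk}\frac{D(1/2,F)^2}{L(1,\pi_F,\Ad)}\gg k^3 .
\]
They also pointed out that the true order should be $k^3(\log k)^3$. We prove this in the form of an asymptotic formula, with no average over $k$ and no condition on its parity. All $L$-functions below are finite parts. Put
\[
\varpi_F=\frac{16\pi^6}{k^3L(1,\pi_F,\Ad)} .
\]

\begin{theorem}\label{thm1}
There is $\delta>0$ such that $\sum_{F\in\Bk}\varpi_F=1+O(k^{-\delta})$ and
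\[
\sum_{F\in\Bk}\varpi_F\,D(1/2,F)^2=\mathsf P(\log k)+O(k^{-\delta}).
\]
Here $\mathsf P(x)=\frac83x^3+\cdots$ is the cubic polynomial
\[
\mathsf P(x)=\res_{u=0}\res_{s=0}\frac{4(u^2-s^2)}{su^3}e^{2x(s+u)}\mathcal Z(s)\mathcal Z(u)\zeta(1+s+u),\qquad
\mathcal Z(s)=\frac{\Gamma(\frac14+\frac s2)\zeta(1+2s)}{\Gamma(\frac14)(4\pi^{5/2})^{s}} .
\]
\end{theorem}

The leading term is $\frac1{24}(\log k^4)^3$, as predicted for a symplectic family in \cite{CFKRS}. A first consequence is the Lindel\"of hypothesis in mean square, where convexity gives only $k^{5+\varepsilon}$.

\begin{cor}
We have $\sum_{F\in\mathcal B_k}D(1/2,F)^2\ll_\varepsilon k^{3+\varepsilon}$.
\end{cor}

Indeed, for $F\in\Bk$ the adjoint $L$-function is the symmetric square $L$-function of a tempered \cite{We} symplectic cusp form on ${\rm GL}(4)$. It is entire by \cite{BG} and the functional equation, so $L(1,\pi_F,\Ad)\ll k^\varepsilon$ by convexity. Each of the $O(k)$ lifts has $D(1/2,F)=\zeta(1/2)L(0,f)L(1,f)\ll k^{1+\varepsilon}$, where $f$ is the underlying elliptic form.

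The power saving leaves room for a mollifier.

\begin{cor}\label{cor3}
There is $c>0$ such that for every sufficiently large $k$,
\[
\sum_{F\in\Bk,\ D(1/2,F)\neq0}\varpi_F\geq c\sum_{F\in\Bk}\varpi_F .
\]
\end{cor}

\subsection{Sketch of the proof}
The weights in Kitaoka's formula contain two central spinor $L$-values, which makes a second moment very expensive. We therefore do not use holomorphic forms at all. The packet of $F$ contains a generic cusp form with the same Hecke eigenvalues, and the square of its first Whittaker coefficient is proportional to $\varpi_F$. Its archimedean component is a discrete series that is not integrable. In Section \ref{sec3} we construct a compactly supported Whittaker function that isolates this representation up to a power saving. The second moment then becomes the squared norm of a smooth sum of about $k^2$ Poincar\'e series.

Poisson summation turns this sum into a sum of Jacobi--Eisenstein series, one for each primitive vector $v$ of the lattice $\Z^4g$. The main observation is that, for scalar weight, only vectors of essentially bounded length occur, and these lie within about $k^{-1/2}$ of a fixed quadratic cone. The first property makes the trivial bound for the off-diagonal terms roughly as large as the main term. The second gives a saving, because two different lattice vectors are rarely both so close to the cone.

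There are two configurations in which this geometric argument fails. If the two vectors span an isotropic plane, we use Burgess' bound (Section \ref{sec7}). If they span a symplectic plane close to the cone, we restrict to a copy of $\SL_2$ and use the bounds of Weil and Kim--Sarnak (Section \ref{sec8}). One secondary main term remains. We never compute it, since it cancels against the corresponding term of a moment that vanishes by the functional equation.

\subsection{Further results and remarks}
We prove a twisted version of Theorem \ref{thm1}. Write
\[
D(s,F)=\zeta(2s)\sum_{m\ge1}\frac{A_F(m)}{m^{s}},\qquad
D_\infty(s)=(4\pi^{5/2})^{-s}\,\Gamma(\tfrac s2)\Gamma(s+k-1)\Gamma(s+k-2),
\]
and $\mathcal G_k(s)=D_\infty(\frac12+s)/D_\infty(\frac12)$. Let $\E$ denote expectation when the Satake parameters at the various primes are independent and Haar distributed in ${\rm SO}(5)$. For $h=A(b_1)A(b_2)$ let $Z_h(s)$ and $Z_h(s,u)$ be the meromorphic continuations of $\E(hD(\frac12+s))$ and $\E(hD(\frac12+s)D(\frac12+u))$.

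\begin{theorem}\label{thm4}
There is $\delta>0$ such that for $b_1b_2\le k^\delta$,
\begin{align*}
\sum_{F\in\Bk}\varpi_Fh(F)D(1/2,F)&=\res_{s=0}\frac2s\mathcal G_k(s)Z_h(s)+O(k^{-\delta}),\\
\sum_{F\in\Bk}\varpi_Fh(F)D(1/2,F)^2&=\res_{u=0}\res_{s=0}\frac{4(u^2-s^2)}{su^3}\mathcal G_k(s)\mathcal G_k(u)Z_h(s,u)+O(k^{-\delta}).
\end{align*}
\end{theorem}

The constants $\delta$ and $c$ are very small, and we have not tried to optimize them. We cannot remove the weights from Corollary \ref{cor3}, for want of a good lower bound for $L(1,\pi_F,\Ad)$.

Moments of spinor $L$-functions in this family were computed in \cite{Bl}, and low-lying zeros of standard $L$-functions are studied in \cite{KWY,Zh}. Upper bounds for second moments over long families of Maass forms on ${\rm GSp}(4)$ appear in \cite{CLM}. The genus one analogue of Theorem \ref{thm1} concerns symmetric square $L$-functions. To our knowledge it is known only after averaging over the weight \cite{Kh,BF}.

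Several ideas below are borrowed. The link between standard $L$-functions and Jacobi--Eisenstein series underlies the integral representations of \cite{GRS}. Microlocalized vectors, and savings from transversality, are central to the work of Nelson--Venkatesh \cite{NV} and Nelson \cite{Ne}. The mollifier is handled by contour integrals as in \cite{CSn}.

\section{Notation and Preliminaries}

\subsection{General notation}
Put $\ell=k-1$ and $R=k^\eta$, where $\eta>0$ is a sufficiently small constant. The letter $C$ denotes absolute constants, independent of $\eta$ and not always the same. We write $A\preccurlyeq B$ for $A\ll R^CB$, and $A\approx B$ for $A\preccurlyeq B\preccurlyeq A$. Negligible means $O_A(k^{-A})$ for all $A$. We put $e(x)=e^{2\pi ix}$, $d^\times x=dx/x$, $\partial=x\,d/dx$ and $\hat V(s)=\int_0^\infty V(x)x^sd^\times x$.

Let $G=\Sp_4(\R)/\{\pm1\}$ and $\Gamma=\Sp_4(\Z)/\{\pm1\}$, with ${\rm vol}(\Gamma\bs G)=1$. Matrices act on row vectors and preserve $[x,y]=x_1y_3+x_2y_4-x_3y_1-x_4y_2$. The standard basis is $e_1,\dots,e_4$. Let
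\begin{gather*}
\mm(A)=\begin{pmatrix}A&\\&A^{-\top}\end{pmatrix},\qquad
\uu(x_1,x_2,x_3)=\begin{pmatrix}I&\left(\begin{smallmatrix}x_1&x_2\\x_2&x_3\end{smallmatrix}\right)\\&I\end{pmatrix},\\
\nn(x)=\mm\left(\begin{smallmatrix}1&x\\0&1\end{smallmatrix}\right),\qquad
\nb(\lambda)=\mm\left(\begin{smallmatrix}1&0\\\lambda&1\end{smallmatrix}\right),\qquad
\ts(a)=\mm\left(\begin{smallmatrix}a&0\\0&1\end{smallmatrix}\right).
\end{gather*}
The matrices $\uu$ form the unipotent radical $U$ of the Siegel parabolic $P$. On $N=U\nn(\R)$ we have the character $\psi(\uu(x_1,x_2,x_3)\nn(x))=e(x+x_3)$. Unipotent groups carry Lebesgue measure. We identify the maximal compact subgroup $K$ with ${\rm U}(2)/\{\pm1\}$ by $\left(\begin{smallmatrix}A&B\\-B&A\end{smallmatrix}\right)\mapsto A+iB$, and use the coordinates
\[
g=\uu(x_1,x_2,x_3)\,\nn(x)\,\mm(\diag(a_1,a_2))\,\kappa,\qquad y=a_1/a_2,\qquad z=2\pi a_1a_2/\ell .
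\]
The measure on $N\bs G$ is a constant times $a_1^{-4}a_2^{-2}d^\times a_1d^\times a_2\,d\kappa$. The last two rows of $g$, defined up to a common sign, are
\begin{equation}\label{rows}
f=e_3g=a_1^{-1}e_3\kappa,\qquad v=e_4g=a_2^{-1}(e_4-xy^{-1}e_3)\kappa .
\end{equation}

We embed $\SL_2$ in the first and third coordinates. It contains $\ts(a)$, $\uu(x)=\uu(x,0,0)$, the rotations $\kk(\theta)$ and $\sigma_c=\left(\begin{smallmatrix}0&-1/c\\c&0\end{smallmatrix}\right)$. The stabilizer $J$ of $e_4$ is the Jacobi group. It is the semidirect product of this $\SL_2$ with the Heisenberg group $\{\nb(\lambda)\uu(0,x_2,x_3)\}$, and its centre is $Z=\{\uu(0,0,x_3)\}$.

\subsection{The standard $L$-function}\label{sec22}
The coefficient $A(p^j)$ is the irreducible character of ${\rm SO}(5)$ of highest weight $(j,0)$. Hence the $A(m)$ are real and orthonormal for $\E$. For $F\in\Bk$ they are $O(m^\varepsilon)$ by \cite{We}, and $D_\infty(s)D(s,F)$ is entire and invariant under $s\mapsto1-s$. With $E(s)=(1-4s^2)e^{s^2}$ define
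\[
S_F(V)=\sum_{m\ge1}\frac{A_F(m)}{m^{1/2}}V(m),\qquad
V_j(x)=\int_{(2)}\frac2{s^j}\,\mathcal G_k(s)E(s)\zeta(1+2s)x^{-s}\frac{ds}{2\pi i}.
\]
Shifting the contour and applying the functional equation gives
\begin{equation}\label{afe}
S_F(V_1)=D(1/2,F),\qquad S_F(V_{-1})=0,\qquad\text{and clearly}\quad\partial^2V_j=V_{j-2}.
\end{equation}

A \emph{weight function} is a function $V=(\partial+\frac12)\tilde V$, where $\tilde V$ is real, supported in $[1/4,Rk^2]$, and satisfies $\partial^j\tilde V\ll_j(\log k)^4$. In particular
\begin{equation}\label{zero}
\hat V(1/2)=0.
\end{equation}
Since $E(1/2)=0$, the functions $V_1,V_3$ have this shape apart from the support condition. Cutting off $\tilde V_j$ smoothly below $1/2$ and above $Rk^2/2$ changes $S_F(V_j)$ and $S_F(\partial^2V_j)$ negligibly. So we may treat $V_1,V_3$ as weight functions.

Let $b=b_1b_2\le R$, and let $T$ be the Hecke operator on $L^2(\Gamma\bs G)$ with Satake transform $h=A(b_1)A(b_2)$. It is a linear combination, with coefficients $O(b^C)$, of $O(b^C)$ operators $\Psi\mapsto\sum_{\gamma\in\Gamma\bs\cH}\Psi(\gamma\,\cdot)$. Here $\cH=\cH^{-1}$ is a double coset of symplectic matrices with entries in $b^{-1}\Z$, and $\#\Gamma\bs\cH\le b^C$.

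\subsection{The generic member of the packet}
We denote infinitesimal characters by $(\nu_1,\nu_2)$, where $(\nu_2+\nu_1,\nu_2-\nu_1)$ are the exponents of $a_1,a_2$. Siegel forms of weight $k$ have $\nu=(\ell-\frac12,\frac12)$. Let $\Omega_1,\Omega_2$ be the central elements of the enveloping algebra acting by
\[
\Omega_1=\nu_1^2+\nu_2^2-(\ell-\tfrac12)^2-\tfrac14,\qquad \Omega_2=(\nu_1^2-\tfrac14)(\nu_2^2-\tfrac14),
\]
and let $\pr$ be the orthogonal projection onto their common kernel.

\begin{lemma}\label{gap}
If $\Psi$ is a smooth vector in $L^2(\Gamma\bs G)$ or in $L^2(N\bs G,\psi)$, then
\[
\|\Psi-\pr\Psi\|\ll k^{-1}\|\Omega_1\Psi\|+k^{-2}\|\Omega_2\Psi\| .
\]
\end{lemma}

\begin{proof}
The numbers $\nu_i^2-\frac14$ are the roots of $x^2-(\ell^2-\ell+\Omega_1)x+\Omega_2$. If $|\Omega_i|\le ck^i$ for $i=1,2$, then $\nu=(\ell-\frac12,\frac12)+O(c)$ up to order and signs. It suffices to show that, for small $c$, this forces $2\nu\in\Z^2$ throughout the spectrum.

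A representation unitarily induced from a proper parabolic subgroup has one of $\nu_1,\nu_2,\nu_1\pm\nu_2$ purely imaginary, and so is excluded. This settles the continuous spectrum of $\Gamma\bs G$. It also settles $L^2(N\bs G,\psi)$, which is tempered, because discrete series have $2\nu\in\Z^2$.

Now $L^2(\Gamma\bs G)$ is the level one part of the automorphic spectrum of ${\rm PGSp}_4$. By Arthur's classification \cite{Ar} (see \cite{Sc}), its discrete part has parameters of four kinds: a cusp form on ${\rm GL}(4)$, a pair of cusp forms on ${\rm GL}(2)$, a Saito--Kurokawa parameter, or the trivial representation. The last has bounded $\nu$. The infinitesimal character of a cusp form on ${\rm GL}(n)$, $n\le4$, is made up of single entries $s$ and pairs $s\pm m/2$ with $m\in\Z$, where $|\Re s|\le\frac12-\frac1{17}$ by the Luo--Rudnick--Sarnak bound \cite{MS}. So none of $\pm\nu_i$ can be a single entry, and $\nu_i$ can only be paired with $-\nu_i$. Since $\nu_2=\frac12$ in the Saito--Kurokawa case, we get $2\nu\in\Z^2$ in all cases.
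\end{proof}

Let $\phi\in L^2(N\bs G,\psi)$ be smooth and compactly supported modulo $N$. Put
\[
\phi_m(g)=m^{-2}\phi(\ts(m)g),\qquad
\cP_V(g)=\sum_{m\ge1}\frac{V(m)}{m^{1/2}}\sum_{\gamma\in N(\Z)\bs\Gamma}\phi_m(\gamma g).
\]
Note that $\|\phi_m\|=\|\phi\|$.

\begin{lemma}\label{pet}
With a constant $c_k=1+O(1/k)$ we have
\[
\langle T\pr\cP_V,\pr\cP_{V'}\rangle=c_k\|\pr\phi\|^2\sum_{F\in\Bk}\varpi_Fh(F)S_F(V)S_F(V').
\]
\end{lemma}

\begin{proof}
Consider the parameters with $\nu=(\ell-\frac12,\frac12)$. Pairs do not occur, as there is no cusp form of weight two and level one. Saito--Kurokawa representations are non-generic at the finite places, hence orthogonal to $\cP_V$. For a cusp form on ${\rm GL}(4)$, the archimedean packet consists of the holomorphic and the generic discrete series. By \cite{Ar} both occur exactly once, and the second is globally generic. These parameters therefore correspond bijectively to $F\in\Bk$.

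The generic discrete series has two constituents on $G$, exactly one of which is $\psi$-generic. Call it $\mathsf D$, and let $\iota_F:\mathsf D\to L^2(\Gamma\bs G)$ be the isometric embedding attached to $F$. Normalize its Whittaker functions by $|W_{\mathbf v}(1)|^2=\int_N\langle n\mathbf v,\mathbf v\rangle\bar\psi(n)\,dn$. By Schur orthogonality, $\|W_{\mathbf v}\|^2=\|\mathbf v\|^2/d_k$, where
\[
d_k=(2k-2)(2k-3)(2k-4)/69120
\]
is the formal degree, the same as for the holomorphic discrete series. The $W_{\mathbf v}$ span the image of $\pr$ in $L^2(N\bs G,\psi)$.

The $\psi$-coefficient of $\iota_F\mathbf v$ equals $\rho_FW_{\mathbf v}$ for a constant $\rho_F$. The formula conjectured by Lapid and Mao \cite{LM} and proved by Furusawa and Morimoto \cite[Theorem 6.3]{FM} (see also \cite{CI}) says in this normalization that
\[
|\rho_F|^2=\zeta(2)\zeta(4)/L(1,\pi_F,\Ad).
\]
Unfolding and the Casselman--Shalika formula \cite{CS} give $\langle\iota_F\mathbf v,\cP_V\rangle=\rho_FS_F(V)\langle W_{\mathbf v},\phi\rangle$. We sum over an orthonormal basis of $\mathsf D$ and note that $8640\,\zeta(2)\zeta(4)=16\pi^6$.
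\end{proof}

\subsection{Poincar\'e series for $\SL_2$}
The next bound requires no smoothness of the seed.

\begin{lemma}\label{sl2}
Let $3\le L\preccurlyeq1$ and $0\le l\le k$ be integers, and let $Y\ge k^{-2}$. Let $\varphi$ be a bounded function on $\SL_2(\R)$, supported in $\Im(gi)\approx Y$, with $\varphi(\uu(x)g)=e(l^2x/L)\varphi(g)$. If $l\ne0$, let $l'$ be the largest divisor of $l$ coprime to $L$. If $l=0$, put $l'=1$ and assume that $\varphi$ has integral zero over $\uu(\R)\bs\SL_2(\R)$. Then
\[
\int_{\Gamma(L)\bs\SL_2(\R)}\Big|\sum_{\gamma\in\uu(L\Z)\bs\Gamma(L)}\varphi(\gamma g)\Big|^2dg\preccurlyeq(l')^{7/16}\Big(1+\frac1{l'Y^{1/2}}\Big)\int_{\uu(\R)\bs\SL_2(\R)}|\varphi|^2 .
\]
\end{lemma}

\begin{proof}
First let $\varphi$ have frequency $n/L$ with $1\le n\le k^2$. Unfolding gives $L\|\varphi\|^2$ plus a sum, over $0\ne c\equiv0\pmod L$, of a Kloosterman sum times $\int_{\SL_2(\R)}\varphi(\sigma_cg)\bar\varphi(g)\,dg$. The integrand vanishes unless $c\preccurlyeq1/Y$ and both $\Re(gi)$ and $\Re(\sigma_cgi)$ are $\preccurlyeq1/|c|$. By Cauchy--Schwarz the integral is $\preccurlyeq\|\varphi\|^2/|c|$. The Kloosterman sum is a weighted average of the classical sums $S(n+jc,n;cL)$, $j$ mod $L$, and so is $\preccurlyeq(n,c)^{1/2}|c|^{1/2}$ by Weil's bound. The total is $\preccurlyeq(1+Y^{-1/2})\|\varphi\|^2$.

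Dually, let $\Psi_n$ be the Fourier coefficient of frequency $n/L$ of $\Psi\in L^2(\Gamma(L)\bs\SL_2(\R))$. Then
\begin{equation}\label{dual}
\int_{\Im(gi)\approx Y}|\Psi_n|^2\preccurlyeq(1+Y^{-1/2})\|\Psi\|^2 .
\end{equation}
This also holds, trivially, when $n=0$ and $Y\succcurlyeq1$.

The series in the lemma is orthogonal to the constants, so we need only test it against such $\Psi$. On these the Hecke operator $T_n$, $(n,L)=1$, has norm $O(n^{7/64+\varepsilon})$ by \cite{KS}. If $l\neq0$, then
\[
(T_{l'^2}\Psi)_{(l/l')^2}(g)=l'\,\Psi_{l^2}(\ts(1/l')g).
\]
The right side is an isometric rescaling that moves height $Y$ to height $l'^2Y$, and \eqref{dual} gives the claim. If $l=0$ and $Y<1$, take a prime $p\nmid L$ with $p\approx1/Y$. With $\langle p\rangle$ the diamond operator,
\[
p^{1/2}\Psi_0(\ts(p^{-1/2})g)=(T_p\Psi)_0(g)-p^{-1/2}(\langle p\rangle\Psi)_0(\ts(p^{1/2})g).
\]
Integrating the square over $\Im(gi)\approx1$ bounds the left side of \eqref{dual} by $\preccurlyeq Y^{-7/32}\|\Psi\|^2$.
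\end{proof}

\subsection{Oscillatory integrals}
For $\mu\in\frac12+\Z$ let
\[
I_\mu(s,\xi)=\int_\R(1+x^2)^{-(1+s)/2}e^{i\mu\arctan x}e(\xi x)\,dx .
\]
For $\xi=0$ this is a beta integral,
\begin{equation}\label{beta}
I_\mu(s,0)=\int_{-\pi/2}^{\pi/2}(\cos\theta)^{s-1}e^{i\mu\theta}d\theta=\frac{2^{1-s}\pi\,\Gamma(s)}{\Gamma(\frac{1+s+\mu}2)\Gamma(\frac{1+s-\mu}2)} .
\end{equation}

\begin{lemma}\label{osc}
Let $t\in\R$. Then $I_\mu(it,0)\zeta(2it)/\zeta(1+2it)\ll1$ and
\[
\int_\R|I_\mu(it,\xi)|^2d\xi=\pi,\qquad\int_\R\xi^2|I_\mu(it,\xi)|^2d\xi\ll(1+|t|)^2\mu^2 .
\]
Moreover, for $B\ge1/|\mu|$,
\[
\int_{|\xi|\ge B}|I_\mu(it,\xi)|^2\frac{d\xi}{|\xi|}\ll(1+|t|)^2\min\big(B^{-1},|B\mu|^{-1/2}\big).
\]
\end{lemma}

\begin{proof}
On $\Re s=0$ the modulus of \eqref{beta} is unchanged by $\mu\mapsto-\mu$ and $\mu\mapsto\mu+2$. For $\mu=\frac12$ it is $\sqrt{2\pi}\,|\Gamma(it)/\Gamma(\frac12+it)|$, so the first claim follows from the functional equation of $\zeta$. The next two follow from Plancherel's theorem.

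For the last claim, by a dyadic decomposition it suffices to show
\[
\int_{|\xi|\le B}|I_\mu(it,\xi)|^2d\xi\ll(1+|t|)^2|B/\mu|^{1/2}\qquad(1/|\mu|\le B\le|\mu|/100).
\]
Split the $x$-integral at $|x|=x_0=|\mu/100B|^{1/2}$. The outer part contributes $O(1/x_0)$ by Plancherel. On the inner part the phase has derivative at least $|\mu|/(2+2x^2)$ in absolute value. One integration by parts bounds that part by $O((1+|t|)x_0/|\mu|)$, which is enough.
\end{proof}

\section{The test function}\label{sec3}

Let $\jmath=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$ and $\Xi=\diag(\jmath,\jmath)$. The matrix $\Xi$ lies both in $\Sp_4(\R)$ and in its Lie algebra $\mathfrak g$. It commutes with the torus $K_0\subset K$ generated by the real rotations and the scalars $e^{i\theta}$. For $\sX\in\mathfrak g$, acting by right differentiation, put
\[
\Xi^*(\sX)=-\tfrac12\tr(\sX\Xi),\qquad\tilde\sX=\sX-i\ell\,\Xi^*(\sX).
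\]
We call a smooth $\phi\in L^2(N\bs G,\psi)$ \emph{admissible} if it is supported in
\begin{equation}\label{supp}
|\log(2\pi y/\ell)|+\dist(\kappa,K_0)\le Rk^{-1/2},\qquad R^{-1}\le z\le R,
\end{equation}
and if, for all $j\ge0$ and all $\sX_i$ in a fixed basis of $\mathfrak g$,
\begin{equation}\label{micro}
\tilde\sX_1\cdots\tilde\sX_j\phi\ll_jR^{C(j+1)}k^{11/4+j/2}.
\end{equation}
On \eqref{supp} we have $a_1\approx k$ and $a_2\approx1$, so $\|\phi\|\preccurlyeq1$.

\begin{lemma}\label{quasi}
There is an admissible $\phi$ with $\|\phi\|\asymp1$ such that $k^{-1}\Omega_1\phi$ and $k^{-2}\Omega_2\phi$ are admissible and have norm $O(R^{-1/2})$.
\end{lemma}

\begin{proof}
Let $c(\kappa)=\frac12(1,-i)\kappa(1,i)^\top$ and
\[
\Sigma(g)=\frac{2\pi i(x+iy)}\ell+\log\frac{2\pi y}\ell+1+\log\frac{c(\kappa)^2}{\det\kappa}.
\]
On \eqref{supp} all right derivatives of $\Sigma$ are bounded, and $-\Re\Sigma\asymp\log^2(2\pi y/\ell)+\dist(\kappa,K_0)^2$. At points with $2\pi y=\ell$ and $\kappa\in K_0$ we have $\sX\Sigma=i\,\Xi^*(\sX)$. This is checked directly at $\kappa=1$ and extends by $K_0$-equivariance.

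Call a function $\tau$ on \eqref{supp} \emph{tame} if $\sX_1\cdots\sX_j\tau\ll_jR^{C(j+1)}k^{j/2}$. By the above, $k^{1/2}(\sX\Sigma-i\,\Xi^*(\sX))$ is tame. Hence $k^{11/4}e(x_3)e^{\ell\Sigma}\tau$ is admissible whenever $\tau$ is tame, left $N$-invariant and supported in \eqref{supp}.

Let $\varphi(z)$ be $z^{1/2}e^{-2\pi z}$, cut off smoothly on $[1/R,2/R]$ and $[R/2,R]$. Let $\chi(y,\kappa)$ be a tame cutoff for the first condition in \eqref{supp}, equal to $1$ on a region of half the size. We take
\[
\phi=k^{11/4}e(x_3)\,e^{\ell\Sigma}\det\kappa\cdot z^{3/2}\varphi(z)\,\chi .
\]
Since $a_1^4a_2^2\asymp k^4z^3$, we have $\|\phi\|^2\asymp\int|\varphi|^2d^\times z\asymp1$. Derivatives of $\chi$ live where $e^{\ell\Sigma}$ is negligible, so we ignore $\chi$ from now on. For $p$ in the identity component of $P$ we then have
\[
\phi(p\kappa)=\phi(p)\Theta(\kappa),\qquad\Theta=c^{2\ell}{\det}^{1-\ell}.
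\]

With $E_{ij}$ the elementary matrices, let $M_{ij}=\diag(E_{ij},-E_{ji})$. Let $X_{ij}$ and $Y_{ij}$ have $E_{ij}+E_{ji}$ as upper right and lower left block, respectively, and zeros elsewhere. Then $K_{ij}=X_{ij}-Y_{ij}$ corresponds to $i(E_{ij}+E_{ji})\in\mathfrak u(2)$. If $\left(\begin{smallmatrix}A&B\\B'&-A^\top\end{smallmatrix}\right)\in\mathfrak g$ has eigenvalues $\pm\nu_1\pm\nu_2$, then squaring this matrix shows
\[
4\nu_1^2\nu_2^2=-\det\big((\tr A)A_0+(BB')_0\big)-(B'A-A^\top B')_{12}\,(AB-BA^\top)_{12},
\]
where the subscript $0$ denotes the traceless part. Under the form $\frac12\tr$, the elements $M_{ij},X_{ij},Y_{ij}$ become the functions $A_{ji},B'_{ij},B_{ij}$. By the Poincar\'e--Birkhoff--Witt theorem,
\[
\Omega_1=\Omega_1^M+\mathsf R_1,\qquad\Omega_2=\Omega_2^M-\tfrac14\mathsf W\mathsf W'+\mathsf R_2,
\]
where
\begin{align*}
\mathsf W&=X_{11}M_{21}+X_{12}(M_{22}-M_{11})-X_{22}M_{12},\\
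\mathsf W'&=(M_{11}-M_{22})Y_{12}+M_{21}Y_{22}-M_{12}Y_{11}.
\end{align*}
Here $\Omega_i^M$ is the Harish-Chandra projection to the Levi subgroup of $P$. The remainder $\mathsf R_1$ is a fixed combination of monomials of type $XY$, and $\mathsf R_2$ of monomials of types $XY$, $XMY$, $XM(M_{11}+M_{22})Y$ and $XXYY$.

On the Levi subgroup, $\phi$ is a lowest weight vector of weight $2\ell$ times $z^{3/2}\varphi(z)$. So $\Omega_i^M$ acts by substituting $\nu_1=\ell-\frac12$ and letting $\nu_2$ act on $\varphi$ as $\partial$.

Since $\Omega_i$ is central, we may insert it between $p$ and $\kappa$, with $p$ diagonal, and write $Y=X-K$. Elements $K_{ij}$ on the right then differentiate $\Theta$ from the left. Each of them costs $k^{1/2}$ times a tame factor, because $\Xi^*(K_{ij})=0$. Elements on the left act by
\begin{gather*}
X_{11}=X_{12}=0,\qquad X_{22}=4\pi ia_2^2,\qquad M_{11}+M_{22}=2z\partial_z,\\
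M_{12}=2\pi iy,\qquad M_{21}=2\pi iy-2i\ell,\qquad M_{11}-M_{22}=2\ell-4\pi y .
\end{gather*}
Thus $\mathsf R_1$ and $\mathsf R_2$ cost $k^{1/2}$ and $k^{3/2}$ times tame factors. The operator $\mathsf W$ is multiplication by $8\pi^2a_1a_2=4\pi\ell z$, and
\[
\mathsf W'=8\pi a_2^2(\ell-\pi y)-(\ell-2\pi y)\big(2K_{12}+iK_{11}-iK_{22}\big)+i\ell(K_{11}+K_{22}).
\]
The middle operator kills $\Theta$, since the corresponding complex matrix is traceless and annihilated on the left by $(1,-i)$. The last term acts by $-4\ell$, since $\Theta$ is homogeneous of degree two. The first is $4\pi\ell z$ up to $k^{1/2}$ times a tame function.

Altogether, $k^{-1}\Omega_1\phi$ is $k^{-1/2}$ times an admissible function. Up to an error of the same kind, $k^{-2}\Omega_2\phi$ is obtained from $\phi$ by replacing $\varphi$ with
\[
\big(\partial^2-\tfrac14+4\pi z-4\pi^2z^2\big)\varphi .
\]
This operator annihilates $z^{1/2}e^{-2\pi z}$. Only the two cutoffs contribute, and the result has norm $O(R^{-1/2})$ in $L^2(d^\times z)$.
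\end{proof}

\section{The main terms and the mollifier}

Sections \ref{sec5}--\ref{sec8} are devoted to the following statement.

\begin{prop}\label{key}
Let $\phi$ be admissible and let $V,V'$ be weight functions. Then
\[
\langle T\cP_V,\cP_{V'}\rangle=\|\phi\|^2\,\E\big(hS(V)S(V')\big)+\mathcal J(V,V')+O(k^{-1/500}),
\]
where $\mathcal J$ is a bilinear form, depending on $\phi$ and $T$, with $\mathcal J(\partial V,V')=\mathcal J(V,\partial V')$. If $T=1$, then $\mathcal J(V,V')\ll\|\phi\|^2(\log k)^C$.
\end{prop}

\subsection{Proof of Theorems \ref{thm1} and \ref{thm4}}
Take $\phi$ from Lemma \ref{quasi}. Forming $\cP_V$ commutes with $\Omega_i$. We apply Proposition \ref{key} to $k^{-i}\Omega_i\phi$ with $T=1$, and then Lemma \ref{gap}. This gives
\[
\|\cP_V-\pr\cP_V\|^2\ll R^{-1}(\log k)^C,\qquad\|\phi-\pr\phi\|^2\ll R^{-1}.
\]
As $T$ commutes with $\pr$ and has norm $O(b^C)$, we can now compare Lemma \ref{pet} with Proposition \ref{key}. In the combination
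\[
\{V,V'\}=S(V)S(\partial^2V')-S(\partial^2V)S(V')
\]
the form $\mathcal J$ cancels, and we obtain
\begin{equation}\label{master}
\sum_{F\in\Bk}\varpi_Fh(F)\{V,V'\}_F=\E\big(h\{V,V'\}\big)+O(b^CR^{-1/2}).
\end{equation}

Let $V^*$ be a weight function supported in $[1/2,3/2]$ with $V^*(1)=0$ and $\partial^2V^*(1)=1$. Then $\{\partial^2V^*,V^*\}=1$, which evaluates $\sum\varpi_F$. By \eqref{afe},
\[
\{V_1,V^*\}_F=D(1/2,F),\qquad\{V_1,V_3\}_F=D(1/2,F)^2 .
\]
In the second case the main term of \eqref{master} is
\[
\int_{(2)}\int_{(2)}\Big(\frac4{su}-\frac{4s}{u^3}\Big)E(s)E(u)\mathcal G_k(s)\mathcal G_k(u)Z_h(s,u)\frac{ds\,du}{(2\pi i)^2}.
\]
By orthonormality, $Z_h(s,u)$ is $\zeta(1+2s)\zeta(1+2u)\zeta(1+s+u)$ times a product over $p\mid b$, which is holomorphic and $O(b^C)$ for $\Re s,\Re u\ge-1/4$. The pole along $s+u=0$ is cancelled by the first factor of the integrand. We move $u$ to real part $1/8$, then $s$ to $-1/4$, and in the residue $u$ to $-1/4$. This leaves the double residue at the origin and an error $O(b^Ck^{-1/4})$.

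Near the origin the integrand is $(u-s)s^{-2}u^{-4}$ times a symmetric holomorphic function. The residue is the coefficient of $su^2$ in this function minus that of $u^3$. By symmetry it does not change when the even factors $E(s)E(u)$ are removed. The first moment is treated in the same way. This proves Theorem \ref{thm4}, with $\delta$ a small multiple of $\eta$. Theorem \ref{thm1} follows from Stirling's formula, the leading term being $(\frac12-\frac16)(2\log k)^3$. \qed

\subsection{Proof of Corollary \ref{cor3}}
With $X=k^{\delta/2}$ put
\[
\mathcal M_F=\sum_{n\le X}\frac{\mu(n)A_F(n)}{n^{1/2}}\Big(1-\frac{\log n}{\log X}\Big)^3=\frac6{\log^3X}\int_{(2)}\prod_p\Big(1-\frac{A_F(p)}{p^{1/2+\alpha}}\Big)\frac{X^\alpha}{\alpha^4}\frac{d\alpha}{2\pi i}.
\]
The error terms of Theorem \ref{thm4} contribute $O(k^{-\delta/2})$ to the mollified moments. Since $Z_{A(n)}(s)=\zeta(1+2s)n^{-1/2-s}$, the prime number theorem gives
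\[
\sum_F\varpi_F\mathcal M_FD(1/2,F)=1+\frac{6\log k}{\log X}+o(1).
\]
In the second moment, $Z_h(s,u)$ is replaced under the $\alpha_1,\alpha_2$-integrals by
\[
\frac{\zeta(1+2s)\zeta(1+2u)\zeta(1+s+u)\zeta(1+\alpha_1+\alpha_2)}{\prod_{i=1,2}\zeta(1+s+\alpha_i)\zeta(1+u+\alpha_i)}
\]
times an Euler product that is bounded when all real parts exceed $-1/10$. We integrate over $|s|=1/\log k$, $|u|=2/\log k$ and $\Re\alpha_i=3/\log k$. There the quotient is $O(|\alpha_1\alpha_2|^2\log^4k)$. The remaining factors in the $s,u$-integrals contribute $O(1)$, and each $\alpha_i$-integral contributes $\ll(\log k)^{-3}\int|\alpha|^{-2}|d\alpha|\ll(\log k)^{-2}$. Hence $\sum_F\varpi_F\mathcal M_F^2D(1/2,F)^2\ll1$, and the corollary follows from Cauchy--Schwarz. \qed

\section{Jacobi--Eisenstein series}\label{sec5}

We begin the proof of Proposition \ref{key}. After a dyadic partition of $\tilde V$, which preserves \eqref{zero}, we may assume that $V$ is supported in $[M,4M]$. Put $\varrho=M/k$, so that $1/k\ll\varrho\preccurlyeq k$. The objects attached to $V'$ in the same way carry a prime.

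\subsection{Poisson summation}
Let $\Phi^\circ(g)=\int_0^\infty V(m)m^{-1/2}\phi_m(g)\,dm$. Since $\phi_m(\nn(x)g)=e(mx)\phi_m(g)$, the formulas of Poisson and Plancherel give
\[
\cP_V(g)=\sum_{\gamma\in U(\Z)\bs\Gamma}\Phi^\circ(\gamma g),\qquad\int_{U\bs G}|\Phi^\circ|^2=\|\phi\|^2\int_0^\infty V(m)^2d^\times m .
\]
In the integral defining $\Phi^\circ$, the variable $m$ lies in an interval of relative length $\preccurlyeq k^{-1/2}$ around $\ell/2\pi y$. After removing the factor $e(mx)$, the operator $m\partial_m$ acts on $\phi(\ts(m)g)$ as $\Ad(\kappa^{-1})M_{11}$. This costs $\preccurlyeq k^{1/2}$ by \eqref{supp} and \eqref{micro}, because $\Xi^*(M_{11})=0$. Repeated integration by parts shows that $\Phi^\circ$ is negligible, and rapidly decaying in $x$, unless $x/y\preccurlyeq k^{-1/2}$.

We put $\Phi=\chi_0\Phi^\circ$, where $\chi_0$ is a fixed bump function evaluated at $R^{-C}k^{1/2}x/y$. It is tame, independent of $V$, and left invariant under $U$ and $\ts(a)$, $a>0$. Only $k^{O(1)}$ cosets $N(\Z)\gamma$ contribute at any point, so replacing $\Phi^\circ$ by $\Phi$ causes negligible errors.

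By \eqref{rows} and $e_4\Xi=-e_3$, on the support of $\Phi$ we have
\begin{equation}\label{S}
|v|\approx1,\qquad|f|\approx\varrho,\qquad\angle(\R f,\R v\Xi)\preccurlyeq k^{-1/2},\qquad\Phi\preccurlyeq k^{3/4}\varrho^{-3/2}.
\end{equation}
Let $q(x,y)=[x,y\Xi]$, a symmetric form of signature $(2,2)$. Since $[v,f]=0$, \eqref{S} implies
\begin{equation}\label{cone}
q(v,v)\preccurlyeq k^{-1/2}.
\end{equation}
By Mellin inversion,
\[
\Phi=\int_{(2)}\hat V(s)\Phi_s\frac{ds}{2\pi i},\qquad\Phi_s(g)=\chi_0(g)\int_0^\infty m^{-3/2-s}\phi(\ts(m)g)\,d^\times m,
\]
and $\Phi_s(\ts(a)g)=a^{3/2+s}\Phi_s(g)$ for $a>0$.

\subsection{The Fourier expansion}
Define
\[
\cE(g)=\sum_{\gamma\in U(\Z)\bs J(\Z)}\Phi(\gamma g)=\sum_{\gamma\in\uu(\Z)\bs\SL_2(\Z)}\ \sum_{\lambda\in\Z}\Phi(\nb(\lambda)\gamma g).
\]
Since $J$ fixes $v$, the function $\cE$ is supported where $|v|\approx1$ and \eqref{cone} holds. Write $\cE=\cE^\flat+\cE^\sharp$, where $\cE^\flat$ collects the terms with $\gamma\in P$. A subscript $n,r$ denotes the Fourier coefficient for the character $e(nx_1+rx_2+x_3)$ of $U$, and $\Delta=r^2-4n$. We have
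\begin{equation}\label{heis}
\Phi(\nb(\lambda)\uu(x_1,x_2,x_3)g)=e(\lambda^2x_1+2\lambda x_2+x_3)\Phi(\nb(\lambda)g),\qquad\nb(\lambda)\sigma_c=\sigma_c\uu(0,-\lambda/c,0).
\end{equation}
In particular, $\cE^\flat$ has only coefficients with $\Delta=0$.

For $v\ne0$ choose $g_v\in\mm(\diag(1,|v|^{-1}))K$ with $e_4g_v=v$. On $U\bs G$ we use the coordinates $\nb(\lambda)\ts(a)\kk(\theta)g_v$, in which the measure is a constant times $d\lambda\,a^{-2}d^\times a\,d\theta\,dv$. Here $a=a(g)=1/\dist(f,\R v)$. Put
\[
H(g)=\max_{\gamma\in\SL_2(\Z)}a(\gamma g),\qquad
\mathcal I_\Delta(a)=a^{-2}\int|\cE^\sharp_{n,r}(\nb(\lambda)\ts(a)\kk(\theta)g_v)|^2\,d\lambda\,d\theta\,dv .
\]

\begin{lemma}\label{jac}
{\rm(a)} We have $\int_0^\infty\mathcal I_0(a)\,d^\times a\ll\|\Phi\|^2$ and $\|\cE\|\ll\|\Phi\|$. Moreover $\mathcal I_0(a)\ll_A(k^{1/2}a)^{-2A}$ for all large integers $A$.

{\rm(b)} If $\Delta\neq0$ and $B=|\Delta|a_0^2\succcurlyeq1$, then
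$\int_{a_0}^\infty\mathcal I_\Delta(a)\,d^\times a\preccurlyeq|\Delta|^{2/5}\min(B^{-1},k^{-1}B^{-1/2})$.

{\rm(c)} If $\varrho\succcurlyeq1$, then $\int_{J(\Z)\bs G}|\cE|^2H^2\preccurlyeq1$.
\end{lemma}

\begin{proof}
\emph{Step 1: a formula for the coefficients.} As in \cite[\S2]{EZ}, the Bruhat decomposition and \eqref{heis} produce the Dirichlet series
\[
\sum_{c\ge1}c^{-3/2-s}\sideset{}{^*}\sum_{d\bmod c}\ \sum_{\lambda\bmod c}e\Big(\frac{d(\lambda^2-r\lambda+n)}c\Big)=\frac{L_\Delta(1/2+s)}{\zeta(1+2s)}.
\]
Here $L_0(s)=\zeta(2s-1)$. For $\Delta\ne0$, $L_\Delta$ is the Dirichlet $L$-function of the character of $\Q(\sqrt\Delta)$, times a finite Dirichlet series that is $O(|\Delta|^\varepsilon)$ on the critical line. We obtain
\[
\cE^\sharp_{n,r}(g)=\int_{(2)}\hat V(s)\frac{L_\Delta(\frac12+s)}{\zeta(1+2s)}\sum_\pm\int_{\R^2}\Phi_s(\sigma_{\pm1}\uu(x_1,x_2,0)g)\,e(-nx_1-rx_2)\,dx_1dx_2\frac{ds}{2\pi i}.
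\]

Let $\omega$ be the Schr\"odinger--Weil representation of the double cover of $J$ on $L^2(\R,d\lambda)$. In it $U$ acts by the multiplier in \eqref{heis}, $\nb$ by translation, $\ts(a)$ by unitary dilation and $\sigma_1$ by a Fourier transform. View $\mathbf f_s(g):\lambda\mapsto\Phi_s(\nb(\lambda)g)$ as a vector in this space. For $j$ in the double cover of $\SL_2(\R)$ put $\mathbf F(j)=\omega(j)^{-1}\mathbf f_s(jg_v)$. Then
\[
\mathbf F(\uu(x)\ts(a)\kk(\theta))=a^{1+s}\sum_{\mu\in\frac12+\Z}\mathbf c_\mu(s,v)e^{i\mu\theta},\qquad\mathbf c_\mu(s,v)\in L^2(\R).
\]
Take $g=\nb(\lambda-r/2)jg_v$ and move $\nb(\lambda-r/2)$ to the left. By \eqref{heis} the $x_2$-integral becomes a Fourier transform. As a function of $\lambda$, the $x_1,x_2$-integral is then a constant times $\omega(j)\int_\R\mathbf F(\sigma_{\pm1}\uu(x)j)e(\Delta x/4)\,dx$. Hence, for $j=\ts(a)\kk(\theta)$ and certain constants $\epsilon_\mu\ll1$,
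\begin{equation}\label{four}
\cE^\sharp_{n,r}(\nb(\,\cdot-\tfrac r2)jg_v)=\omega(j)\int_{(2)}\hat V(s)\frac{L_\Delta(\frac12+s)}{\zeta(1+2s)}a^{1-s}\sum_\mu\epsilon_\mu I_\mu\Big(s,\frac{\Delta a^2}4\Big)\mathbf c_\mu(s,v)e^{i\mu\theta}\,ds .
\end{equation}
By \eqref{zero} the contour can be moved to any line $\Re s\ge0$.

\emph{Step 2: the size of $\mathbf c_\mu$.} At $a=1$ we have $\Phi_s\ll R^{C(1+\Re s)}k^{3/4-\Re s}$. By \eqref{S} and \eqref{cone}, each of $\lambda,\theta,v$ is confined to a set of measure $\preccurlyeq k^{-1/2}$. Therefore
\begin{equation}\label{cmu}
\int\sum_\mu\|\mathbf c_\mu(it,v)\|^2dv\preccurlyeq1\qquad(t\in\R).
\end{equation}

We claim that only $|\mu|\approx k^2$ matters. Consider right differentiation of $j\mapsto\Phi_s(jg_v)$ on $J$. The Heisenberg generators $M_{21},X_{12}$ act on the values of $\mathbf F$ through $d\omega$. The generator $\mathsf K$ of $\kk(\theta)$ acts as $\partial_\theta+d\omega(\mathsf K)$, and $d\omega(\mathsf K)$ is the harmonic oscillator. So
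\[
\partial_\theta=\mathsf K-ic_0(M_{21}^2+X_{12}^2)
\]
with a real constant $c_0\ne0$. On $G$, each $\sX$ here acts as $\Ad(g_v^{-1})\sX$. By \eqref{micro}, this is the scalar $i\ell\,\Xi^*(\Ad(g_v^{-1})\sX)$ plus an operator that costs $\preccurlyeq k^{1/2}$ at each application.

By \eqref{rows} we may choose the $K$-component of $g_v$ within $\preccurlyeq k^{-1/2}$ of $K_0$. Then $|\Xi^*(\Ad(g_v^{-1})M_{21})|\asymp|v|$. Consequently there is a real number $\mu_v$ with $|\mu_v|\approx k^2$ such that each application of $\partial_\theta-i\mu_v$ to $\mathbf F$ costs $\preccurlyeq k^{3/2}$. Thus $\mathbf c_\mu(s,v)\ll_A(k+|\mu|)^{-A}$ unless $|\mu|\approx k^2$, uniformly on vertical lines.

\emph{Step 3: the estimates.} For $\Delta=0$ take $\Re s=0$ in \eqref{four}. Plancherel's theorem and the first claim of Lemma \ref{osc} give the first bound in (a). The second follows, since $\|\cE\|^2=\int_{U\bs G}\cE_{0,0}\bar\Phi$ and $\cE^\flat_{0,0}=\Phi+\Phi(\ts(-1)\,\cdot)$. For the third take $\Re s=A$. Integration by parts in \eqref{beta} gives $I_\mu(s,0)\ll_A|s/\mu|^{A-1}$, so that $\mathcal I_0(a)^{1/2}\ll_Ak^3(R^C\varrho/ak^2)^A$. This suffices because $\varrho\preccurlyeq k$.

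For $\Delta\ne0$ take $\Re s=0$. By Cauchy--Schwarz,
\[
\mathcal I_\Delta(a)\preccurlyeq\int_\R\frac{|L_\Delta(\frac12+it)|^2}{(1+|t|)^{10}}\int\sum_\mu\Big|I_\mu\Big(it,\frac{\Delta a^2}4\Big)\Big|^2\|\mathbf c_\mu(it,v)\|^2\,dv\,dt .
\]
Now (b) follows from Step 2, Lemma \ref{osc} and Burgess' bound $L_\Delta(\frac12+it)\ll(1+|t|)|\Delta|^{3/16+\varepsilon}$ \cite[Theorem 12.9]{IK}.

For (c), a fundamental domain is contained in $a\ge1/2$, and $H=a$ on it. We apply Parseval's identity on $U$. The part $\cE^\flat$ lives on $a\approx1/\varrho\preccurlyeq1$ and is harmless. So is the term $\Delta=0$ of $\cE^\sharp$, by (a). For $\Delta\ne0$, Lemma \ref{osc} gives
\[
\int_{1/2}^\infty\Big|I_\mu\Big(it,\frac{\Delta a^2}4\Big)\Big|^2a^2\,d^\times a\ll\frac{(1+|t|)^2}{|\Delta|}\min\Big(1,\frac{\mu^2}{\Delta^2}\Big).
\]
We sum over $\Delta$ using $\sum_{0<|\Delta|\le X}|L_\Delta(\frac12+it)|^2\ll(1+|t|)X^{1+\varepsilon}$, which follows from \cite[Theorem 2]{HB}, and conclude by \eqref{cmu}.
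\end{proof}

\section{The diagonal terms}\label{sec6}

By linearity we may assume that $T$ comes from a single double coset $\cH$, and we let $h$ be its Satake transform. Up to a negligible error,
\[
\langle T\cP_V,\cP_{V'}\rangle=\int_{U(\Z)\bs G}\ \sum_{\gamma\in U(\Z)\bs\cH}\Phi(\gamma g)\overline{\Phi'(g)}\,dg .
\]
Put $w=e_4\gamma\in b^{-1}\Z^4$, and note that $[w,e_4]=w_2$. Split $\cH$ into the sets
\[
\cH_0:\ w\in\Q e_4,\qquad\cH_1:\ w_2=0,\ w\notin\Q e_4,\qquad\cH_2:\ w_2\neq0 .
\]
Each is stable under inversion and under $J(\Z)$ on both sides. A given $w$ comes from at most $\#\Gamma\bs\cH\preccurlyeq1$ cosets $J(\Z)\gamma$. Let $\mathcal D$ be the contribution of $\gamma\in P$. Let $\mathcal J$, $\mathcal R_1$, $\mathcal R_2$ be the contributions of $\cH_0\setminus P$, $\cH_1\setminus P$, $\cH_2$, respectively.

In $\mathcal D$ we undo the Poisson summation. The coefficient of $V(m)V'(m')/\sqrt{mm'}$ is then
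\[
\int_{N(\Z)\bs G}\ \sum_{\gamma\in N(\Z)\bs(\cH\cap P)}\phi_m(\gamma g)\overline{\phi_{m'}(g)}\,dg=\|\phi\|^2\Big(\frac{m'}m\Big)^2\sum_{n\ts(m'/m)\in N(\Z)\bs\cH}\psi(\ts(m)n\ts(m)^{-1}),
\]
because the characters of $N$ match only for $\gamma\in N\ts(m'/m)$. The factor after $\|\phi\|^2$ is a matrix entry of $T$ acting on unramified Whittaker functions. By \cite{CS} it is the coefficient of $A(m)$ in the expansion of $hA(m')$ into irreducible characters, that is, $\E(hA(m)A(m'))$. Thus $\mathcal D$ is the main term of Proposition \ref{key}, up to a negligible error.

In $\mathcal J$, integration over $Z$ forces $w=\pm e_4$. So $\gamma\in J\setminus P$, and by \eqref{heis} this means $\gamma\in U\sigma_cU$ for some $c$. Hence $\mathcal J$ is a linear combination, with coefficients independent of $V,V'$, of the integrals
\[
\int_{Z\bs G}\Phi(\sigma_cg)\overline{\Phi'(g)}\,dg .
\]
Replacing $V$ by $V(a\,\cdot)$ replaces $\Phi$ by $a^{3/2}\Phi(\ts(a)^{-1}\cdot)$. Since $\ts(a)^{-1}\sigma_c=\sigma_c\ts(a)$, we get $\mathcal J(V(a\,\cdot),V')=\mathcal J(V,V'(a\,\cdot))$. Differentiating at $a=1$ gives the required symmetry. If $T=1$, then $\mathcal J=\int_{U\bs G}\cE^\sharp_{0,0}\overline{\Phi'}\ll\|\Phi\|\|\Phi'\|$ by Lemma \ref{jac}(a), which is the required bound.

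We can now finish the case $\varrho,\varrho'\le R^{-C}$ with $C$ large. Suppose that $\Phi(\gamma g)\Phi'(g)\neq0$, or that $\phi_m(\gamma g)\phi_{m'}(g)\ne0$. Then $|e_3\gamma g|\preccurlyeq\varrho$. On the other hand $a_1\succcurlyeq1$ and $a_2\approx1$, so every $x\in b^{-1}\Z^4$ outside $\Q e_3$ has $|xg|\succcurlyeq1$. Therefore $\gamma$ stabilizes $\Q e_3$, and in particular $\mathcal J=0$. Undoing the Poisson summation and integrating over the unipotent radical of this stabilizer, we see that the characters match only for $\gamma\in P$. This proves Proposition \ref{key} in this case. By symmetry we assume from now on that
\begin{equation}\label{large}
\varrho'\succcurlyeq1 .
\end{equation}

\section{The isotropic term}\label{sec7}

For $\gamma\in\cH_1$ the vectors $e_4,w$ span an isotropic plane. The group $J(\Z)$ acts transitively on the rational isotropic planes containing $e_4$, with stabilizer $J_\infty=J(\Z)\cap P$. Therefore
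\[
\mathcal R_1=\int_{J_\infty\bs G}\ \sum_{\gamma\in J_\infty\bs(\cH_1\cap P)}\Big(\cE(\gamma g)\overline{\cE'(g)}-\cE^\flat(\gamma g)\overline{\cE'^\flat(g)}\Big)dg .
\]
Now $w=(0,0,w_3,w_4)$ with $w_3\ne0$, and the condition $|wg|\preccurlyeq1$ gives $a(g)\succcurlyeq|w_3|$. We insert the Fourier expansions and integrate over $U$. The coefficient $\cE'_{n,r}$ is paired with at most one coefficient of $\cE$, and only if $nw_3^2+rw_3w_4+w_4^2=1$. Equivalently,
\[
\tau^2-4=\Delta w_3^2,\qquad\tau=2w_4+rw_3\in b^{-1}\Z .
\]
The two discriminants vanish simultaneously. We apply Cauchy--Schwarz. The two resulting factors are interchanged by $(\gamma,g)\mapsto(\gamma^{-1},\gamma g)$, so they have the same shape. Note that $\Delta$ determines $(n,r)$ modulo the action of $\nb(\Z)$.

If $\Delta=0$, there are $\preccurlyeq a(g)$ choices of $w$, and $a(g)\succcurlyeq1$. Every term involves $\cE^\sharp$ or $\cE'^\sharp$, and the corresponding factor is negligible by Lemma \ref{jac}(a). The other factor is $\preccurlyeq k$, as $a\preccurlyeq k$ on the support of $\cE^\flat$ and $\cE'^\flat$.

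If $\Delta\neq0$, then $\tau\ne\pm2$. Each such $\tau$ arises from $\preccurlyeq(1+|\tau|)^\varepsilon$ pairs $(\Delta,w_3)$, and for these $\Delta\preccurlyeq|\Delta|w_3^2\approx1+\tau^2$. Lemma \ref{jac}(b) now yields
\begin{equation}\label{R1}
\mathcal R_1\preccurlyeq\sum_{\tau\in b^{-1}\Z}(1+|\tau|)^{4/5+\varepsilon}\min\Big(\frac1{(1+|\tau|)^2},\frac1{k(1+|\tau|)}\Big)\preccurlyeq k^{-1/5}.
\end{equation}

\section{The symplectic term}\label{sec8}

It remains to bound
\[
\mathcal R_2=\int_{J(\Z)\bs G}\ \sum_{\gamma\in J(\Z)\bs\cH_2}\cE(\gamma g)\overline{\cE'(g)}\,dg .
\]

\subsection{Initial reductions}
Let $\mathcal W(g)$ be the set of $w\in b^{-1}\Z^4$ with
\[
w_2\ne0,\qquad|wg|\preccurlyeq1,\qquad q(wg,wg)\preccurlyeq k^{-1/2}.
\]
By \eqref{cone} only such $w$ contribute, and they satisfy $|w_2|=|[wg,v]|\approx1$. Even without the last condition there are only $\preccurlyeq H(g)$ of them. Indeed, given $w_2$, the pair $b(w_1,w_3)$ lies in a disc of radius $\preccurlyeq1$ in a unimodular plane lattice of minimum $1/H(g)$. There are then $\preccurlyeq1$ choices for $w_4$.

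We also have $H(\gamma g)\approx H(g)$ for all contributing terms. To see this, take $x\in\Z e_1+\Z e_3$ with $\dist(xg,\R v)=1/H(g)$. Add a multiple of $e_4$ to obtain $x'$ with $[x',w]=0$. Then $|x'g|\preccurlyeq1/H(g)$. The vector $x'\gamma^{-1}$ has denominator $\preccurlyeq1$, is symplectically orthogonal to $e_4$, and is not a multiple of $e_4$. Hence $H(\gamma g)\succcurlyeq H(g)$, and the reverse inequality holds by symmetry.

We apply Cauchy--Schwarz with the weights $H^{\mp1}$, and substitute $(\gamma,g)\mapsto(\gamma^{-1},\gamma g)$ in the first factor. The second factor is $\preccurlyeq\int|\cE'|^2H^2\preccurlyeq1$ by \eqref{large} and Lemma \ref{jac}(c). So
\begin{equation}\label{CS}
|\mathcal R_2|^2\preccurlyeq\int_{J(\Z)\bs G}|\cE(g)|^2\,\frac{\#\mathcal W(g)}{H(g)}\,dg .
\end{equation}
Put $\beta=k^{-1/2+1/224}$.

\subsection{The transversal range}
Consider first the $w$ with $|q(v,wg)|\ge\beta$. The functions $|\cE|$ and $H$ are left $Z$-invariant, so we may average the count over $g\mapsto\uu(0,0,x_3)g$ with $0\le x_3\le1$. This replaces $wg$ by $wg+x_3w_2v$. Then $q(wg,wg)$ is a polynomial of degree at most two in $x_3$, with derivative $2w_2q(v,wg)$. The set of $x_3$ on which it is $\preccurlyeq k^{-1/2}$ while its derivative is $\succcurlyeq\beta$ in absolute value has measure $\preccurlyeq k^{-1/2}\beta^{-1}$. By Lemma \ref{jac}(a), this range contributes to \eqref{CS}
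\begin{equation}\label{2a}
\preccurlyeq k^{-1/2}\beta^{-1}\|\cE\|^2\preccurlyeq k^{-1/224}.
\end{equation}

\subsection{The remaining range}
Now let $|q(v,wg)|<\beta$. The vectors $w\in b^{-1}\Z^4$ with $|w_2|\approx1$ fall into $\preccurlyeq1$ orbits under $J(\Z)$. Each orbit contains a vector $w_2e_2j_0^{-1}$, where $j_0$ is a rational element of the Heisenberg group with denominator $\preccurlyeq1$. For a suitable square $L=L_0^2\preccurlyeq1$, its stabilizer contains $j_0\Gamma(L)j_0^{-1}$.

We unfold the sum over the orbit and replace $g$ by $j_0g$. Since $H\succcurlyeq1+1/\varrho$ on the support of $\cE$, it suffices to bound
\begin{equation}\label{tube}
\frac\varrho{1+\varrho}\int_{\Gamma(L)\bs\mathcal T}|\cE(j_0g)|^2dg .
\end{equation}
Here, with $v^*=e_2g$, the set $\mathcal T$ is given by
\[
|v|,\ |v^*|\preccurlyeq1,\qquad q(v,v),\ q(v,v^*),\ q(v^*,v^*)\preccurlyeq\beta .
\]
It is left invariant under $\SL_2(\R)$, and $\SL_2(\R)\bs G$ is the space of pairs $\pm(v,v^*)$ with $[v^*,v]=1$. On $\mathcal T$ the vectors $v^*,v,v^*\Xi,v\Xi$ form a symplectic basis up to errors $\preccurlyeq\beta$. So the differentials of the four quadratic functions $[v^*,v]$, $q(v,v)$, $q(v,v^*)$, $q(v^*,v^*)$ have an exterior product of norm $\succcurlyeq1$. Hence
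\begin{equation}\label{vol}
{\rm vol}(\SL_2(\R)\bs\mathcal T)\preccurlyeq\beta^3 .
\end{equation}

In the series for $\cE(j_0g)$ we split $\SL_2(\Z)$ into classes modulo $L$ and move $j_0$ to the left. We take $L_0$ divisible enough that the commutators of $\Gamma(L)$ with the $\SL_2(\Z)$-conjugates of $j_0$ are integral. By \eqref{heis}, these conjugates then only shift $\lambda$ and introduce constants of modulus one. By the triangle inequality, in $L^2(\Gamma(L)\bs\mathcal T)$ we have
\[
\|\cE(j_0\,\cdot)\|\preccurlyeq\sum_{l\in\Z}\|\mathcal Q_l\|,\qquad\mathcal Q_l(g)=\sum_{\gamma\in\uu(L\Z)\bs\Gamma(L)}\Phi(\nb(l/L_0)\gamma g).
\]
On each $\SL_2(\R)$-orbit, $\mathcal Q_l$ is a Poincar\'e series of frequency $l^2/L$. We determine the support of its seed.

Let $v_1$ be the projection of $v\Xi$ to $\R e_1g+\R e_3g$ along $\R v+\R v^*$. It depends only on the orbit, and $|v\Xi-v_1|\preccurlyeq\beta$. The third row of $\nb(\lambda)g$ is $f-\lambda v$. So \eqref{S} forces
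\[
l\preccurlyeq\beta\varrho,\qquad|f|\approx\varrho,\qquad\angle(\R f,\R v_1)\preccurlyeq\beta .
\]
Choose the base point $g_0$ of the orbit with $e_3g_0=\beta^{-1/2}v_1$ and $e_1g_0$ perpendicular to it, so that $|e_1g_0|\approx\beta^{1/2}$. Then the seed $j\mapsto\Phi(\nb(l/L_0)jg_0)$ is supported on matrices $j\in\SL_2(\R)$ whose bottom row has length $\approx\beta^{1/2}\varrho$. For $l=0$ it has integral zero, because $\int_0^\infty\Phi(\ts(a)g)a^{-2}d^\times a$ is a multiple of $\hat V(1/2)$.

Lemma \ref{sl2} therefore applies with $Y=(\beta\varrho^2)^{-1}$. By \eqref{S} the seed has squared norm $\preccurlyeq k^{3/2}\varrho^{-3}\cdot\beta\varrho^2$. Together with \eqref{vol} this gives
\[
\|\mathcal Q_l\|^2\preccurlyeq(l')^{7/16}\Big(1+\frac{\beta^{1/2}\varrho}{l'}\Big)\frac{k^{3/2}\beta^4}\varrho .
\]
There are $\preccurlyeq1+\beta\varrho$ values of $l$, and $\sum_l1/l'\preccurlyeq1$. By Cauchy--Schwarz, \eqref{tube} is
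\begin{equation}\label{2b}
\preccurlyeq(1+\beta\varrho)^{23/16}\,\frac{1+\beta^{1/2}\varrho}{1+\varrho}\,k^{3/2}\beta^4\preccurlyeq\big(1+(\beta k)^{23/16}\beta^{1/2}\big)k^{3/2}\beta^4\ll k^{-1/32+6/224}=k^{-1/224}.
\end{equation}
In the second step we distinguished the cases $\varrho\le1/\beta$ and $1/\beta<\varrho\preccurlyeq k$.

From \eqref{CS}, \eqref{2a} and \eqref{2b} we get $\mathcal R_2\preccurlyeq k^{-1/448}$. For small $\eta$, this and \eqref{R1} give the error term of Proposition \ref{key}, and all our results are proved. \qed

\end{document}
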